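\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\GG{\mathcal G}
\def\MM{\mathcal M}
\def\AAA{\mathcal A}
\def\Diff{{\rm Diff}}
\def\Ham{{\rm Ham}}
\def\hAut{{\rm hAut}}
\def\Map{{\rm Map}}
\def\id{{\rm id}}

\begin{document}

\title{Finiteness of Hamiltonian Lagrangian Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hamiltonian monodromy group of a simply connected, relatively spin, weakly exact Lagrangian submanifold of dimension $n\geq5$ is finite modulo isotopy, with exponent bounded in terms of $n$ alone. For an arbitrary fundamental group, every monodromy has finite order up to homotopy. The proof relies on a non-linear transfer, applied to a moduli space of discs with moving boundary conditions.
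\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a closed connected Lagrangian submanifold of a symplectic manifold $(M,\omega)$. Throughout, $M$ is closed or convex at infinity, and Hamiltonians have compact support. Write $\Ham_L(M)$ for the group of Hamiltonian diffeomorphisms that preserve $L$. The \emph{Hamiltonian monodromy group} $\GG$ is the image of the restriction map
$$\Ham_L(M)\to\Diff(L).$$
Every isotopy of $L$ extends to a Hamiltonian one, so $\GG$ contains the identity component $\Diff_0(L)$. The monodromy problem asks for the subgroup $\GG/\Diff_0(L)$ of the mapping class group $\pi_0\Diff(L)$.

\medskip
When $L$ bounds holomorphic discs, this group can already be seen on homology. Yau \cite{Yau} computed that action for the Clifford and Chekanov tori, and Augustynowicz, Smith and Wornbard \cite{ASW} studied it for other monotone tori. For some product tori in $\CC^3$ it is infinite \cite{Brendel}.

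\medskip
We are concerned with the case where $L$ is \emph{weakly exact}, meaning that $\omega$ vanishes on $\pi_2(M,L)$. Hu, Lalonde and Leclercq \cite{HLL} proved that $\GG$ then acts trivially on $H_*(L;\ZZ_2)$, and on integral homology under orientation and spin hypotheses; see also \cite{Smith}. Porcelli \cite{Porcelli} extended this, under similar hypotheses, to generalised homology theories and to the free loop space. He deduced that the monodromy is homotopic to the identity in some cases, among them homotopy spheres and surfaces.

These theorems do not see diffeomorphisms that are homotopic to the identity. The higher-dimensional results on isotopy classes that we know of concern the zero section of a cotangent bundle. Certain exotic diffeomorphisms of $S^n$ are not monodromies in $T^*S^n$ \cite{EKS,DRE}, and Courte and Porcelli \cite{CP} proved that $\GG/\Diff_0$ is finite for $T^n\subset T^*T^n$, $n\geq 6$. The parametrised nearby Lagrangian conjecture would have settled the case of all zero sections, but that conjecture is false \cite{OpenAI}.

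\medskip
The goal of this paper is to control the isotopy class of the monodromy in an arbitrary ambient manifold. We call $L$ \emph{relatively spin} if it is oriented and $w_2(L)$ is the restriction of a class $b\in H^2(M;\ZZ_2)$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n\geq5$ there is an integer $C(n)\geq 1$ with the following property. Let $L\subset M$ be a closed, simply connected, relatively spin, weakly exact Lagrangian submanifold of dimension $n$. Then $\GG/\Diff_0(L)$ is finite, and $f^{C(n)}$ is smoothly isotopic to the identity for every $f\in\GG$.
\end{theorem}

Up to homotopy, we need no assumption on $\pi_1(L)$ or on $n$, and we can treat families. Let $\hAut(L)$ be the space of homotopy self-equivalences of $L$.

\begin{theorem}\label{thm:homotopy}
Let $L\subset M$ be a closed, connected, relatively spin, weakly exact Lagrangian submanifold of dimension $n$.
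\begin{enumerate}
\item Every $f\in\GG$ has a positive power that is homotopic to the identity. If $\pi_1(L)$ has no non-trivial finite normal subgroup, the exponent can be chosen to depend only on $n$.
\item For $k\geq2$, the image of the higher monodromy map
$$\pi_k(\Ham(M),\Ham_L(M))\to\pi_{k-1}\hAut(L)$$
is annihilated by a positive integer that depends only on $n+k$.
\end{enumerate}
\end{theorem}

The idea of the proof is the following. A Hamiltonian loop of Lagrangians with monodromy $f$ is a boundary condition for the Cauchy--Riemann equation on the disc. The solutions form a closed manifold $\MM$, and evaluation at one boundary point is a map $e:\MM\to L$ of degree one. Moving that point around the circle gives a homotopy
$$e\simeq f\circ e.$$
This moduli space comes from \cite{HL,HLL}, and its use as a correspondence is due to Porcelli \cite{Porcelli}. On homology one can cancel $e$, thanks to the transfer $e_!$. Homotopy classes of maps cannot be added, so they have no obvious transfer. We construct a substitute by averaging in the nilpotent quotients of a simplicial loop group. The denominators in this average are bounded in terms of $n$, and we obtain a purely topological cancellation theorem (Theorem \ref{thm:cancel}). The same transfer then controls the Pontryagin classes of the mapping torus, and surgery theory finishes the proof.

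The principle that a linear retraction can force a non-linear conclusion has a rational precedent in \cite{Saleh,CPRW}. The surgery argument at the end is the one behind Sullivan's arithmeticity theorem \cite{Sullivan}.

\medskip
Theorem \ref{thm:main} is an obstruction to extension: a mapping class of infinite order never extends to a Hamiltonian diffeomorphism, whatever $M$ is. Here is an example that no homotopy invariant detects. Let $L=S^3\times S^4$, let $\alpha:S^3\to SO(5)$ generate $\pi_3SO(5)=\ZZ$, and put $f(x,y)=(x,\alpha(x)y)$. Some power of $f$ is homotopic to the identity, because $\pi_3(\Map(S^4,S^4),\id)$ is finite. For $j\neq0$ the mapping torus of $f^j$ is a linear $S^4$-bundle over $S^3\times S^1$ with $p_1\neq0$, so $f^j$ is not isotopic to the identity. Hence no $f^j$, $j\neq 0$, is the monodromy of a weakly exact embedding of $S^3\times S^4$.

We do not claim that the finite group in Theorem \ref{thm:main} is trivial. For non-simply connected $L$ we obtain only partial information on isotopy classes; see Remark \ref{rmk:finitepi}.

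\medskip
The paper is organised as follows. In \S\ref{sec:cycle} we construct $\MM$. In \S\ref{sec:homotopy} we prove Theorem \ref{thm:homotopy}, assuming the existence of the transfer, which is established in \S\ref{sec:transfer}. The last section proves Theorem \ref{thm:main}.

\section{A cycle of degree one}\label{sec:cycle}

\subsection{Homotopies and mapping tori}
The \emph{track} of a homotopy $h$ at a point $y$ is the path $h(y):t\mapsto h_t(y)$. Concatenation of homotopies is written from left to right. If $F$ is a self-map of $Y$ and $h$ is a homotopy from $e:B\to Y$ to $Fe$, then
$$h^{(m)}=h\cdot(Fh)\cdots(F^{m-1}h)$$
is a homotopy from $e$ to $F^me$.

\begin{defn}\label{def:triv}
Let $Y$ be a closed connected oriented manifold and let $F:Y\to Y$ fix a point $x_0$. A \emph{degree one trivialisation} of $F$ consists of a closed oriented manifold $\MM$ of the same dimension, a map $e:\MM\to Y$ of degree one, and a homotopy $h$ from $e$ to $Fe$. We require that each component of $\MM$ contain a point $y\in e^{-1}(x_0)$ whose track $h(y)$ is a contractible loop.
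\end{defn}

In this situation $(\MM,e,h^{(m)})$ is a degree one trivialisation of $F^m$.

Let $\gamma:B\times S^1\to P$ be a loop of maps with contractible tracks, and let $\kappa\in H^{k+1}(P;A)$, where $A$ is a local system. We put
$$\partial_\kappa\gamma=\gamma^*\kappa/[S^1]\in H^k(B;A).$$
This is additive in $\gamma$.

The mapping torus of a diffeomorphism $F$ of $L$ is
$$N_F=L\times[0,1]\,/\,(F(x),1)\sim(x,0).$$
A homotopy $h$ from $e:B\to L$ to $Fe$ defines a map $\Psi_h:B\times S^1\to N_F$, $(y,t)\mapsto(h_t(y),t)$. With $p$ the total integral Pontryagin class, we set
$$\wp(h)=\Psi_h^*\,p(N_F)/[S^1]\ \in\ \bigoplus_iH^{4i-1}(B;\ZZ).$$
This class is natural in $B$. If $\gamma$ is a loop of maps at $e$ with contractible tracks, then
\begin{equation}\label{eq:wp}
\wp(\gamma\cdot h)=\partial_{p(L)}\gamma+\wp(h),\qquad \wp(h^{(m)})=m\,\wp(h).
\end{equation}
For the first formula, observe that the extra loop runs inside one fibre of $N_F$. For the second, $\Psi_{h^{(m)}}$ lifts the $m$-fold iterate of $\Psi_h$ to the cyclic cover $N_{F^m}\to N_F$.

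\subsection{Sections over the disc}\label{ss:sections}
From now on $L$ is as in Theorem \ref{thm:homotopy}. Let $g_t$ be a Hamiltonian isotopy from the identity to an element of $\Ham_L(M)$, generated by a Hamiltonian $H_t$ that vanishes for $t$ near $0$ and $1$. Identify $\partial D^2$ with $S^1=\RR/\ZZ$ and put
$$L_t=g_t(L),\qquad N=\{(t,x):x\in L_t\}\subset\partial D^2\times M,\qquad f=(g_1|_L)^{-1}.$$
The map $(x,t)\mapsto(t,g_t(x))$ identifies $N_f$ with $N$. Every element of $\GG$ arises as such an $f$. Running through the loop $L_t$ several times replaces $f$ by a power and $N$ by a cyclic cover.

\begin{lemma}\label{lem:spin}
After replacing $f$ by $f^4$, the manifold $N$ is orientable and $w_2(N)=b|_N$.
\end{lemma}

\begin{proof}
After one squaring, $f$ preserves the orientation. The class $w_2(N)+b|_N$ vanishes on the fibre $L$, so in the Wang sequence it comes from some $a\in H^1(L;\ZZ_2)$. Its pull-back to the double cover comes from $a+f^*a$. This is zero, since $\GG$ acts trivially on $H^*(L;\ZZ_2)$ by \cite[Theorem 1.1]{HLL}.
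\end{proof}

We assume this replacement has been made, and we fix a relative spin structure on $N$. For a smooth map $\phi:(S^1,0)\to(S^1,0)$ let
$$N_\phi=\{(t,x):x\in L_{\phi(t)}\}\subset\partial D^2\times M.$$
It inherits a relative spin structure. Choose a one-form $K$ on $D^2$, with values in functions on $M$, that restricts to $\phi^*(H_t\,dt)$ on the boundary. With the appropriate sign convention for $H$, the closed form $\tau=\omega+dK$ vanishes on $N_\phi$. The connection defined by $\tau$, together with a family of compatible almost complex structures on the fibres, defines an almost complex structure on $D^2\times M$. Let $\MM_\phi$ be the space of holomorphic sections with boundary on $N_\phi$. We regard these sections as maps $v:D^2\to M$, and write $v(t)$ for their boundary values.

\begin{lemma}\label{lem:moduli}
For generic data, $\MM_\phi$ is a closed oriented manifold, whose components may have different dimensions. A generic homotopy of $\phi$ and of the data gives a compact oriented cobordism.
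\end{lemma}

\begin{proof}
Transversality is achieved by perturbing $K$ in the interior of the disc \cite{AS,Seidel}. The relative spin structure gives orientations \cite[Chapter 8]{FOOO}.

For compactness, take two sections and join their values at $0\in S^1$ by a path in $L$. Their difference is then a disc whose boundary lies in $N_\phi$ and projects to a contractible loop in $S^1$. This disc can be deformed, with boundary in $N_\phi$, into the fibre $(M,L)$. By weak exactness its $\tau$-area is zero. So all sections have the same $\tau$-area, and the curvature of the connection then bounds their energy. The bound is uniform in compact families of data. Weak exactness also excludes sphere and disc bubbles, so Gromov compactness applies.
\end{proof}

\subsection{Counting boundary loops}
Fix $x_0\in L$ and write $\pi=\pi_1(L,x_0)\subset\Pi=\pi_1(N,x_0)$. Put $e(v)=v(0)\in L$. For generic data, $x_0$ is a regular value of $e$. A section with $e(v)=x_0$ has a boundary loop $\partial v:t\mapsto(\phi(t),v(t))$ in $N$. Using only the $n$-dimensional components of $\MM_\phi$, we form the signed count
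$$U(\phi)=\sum_{e(v)=x_0}\pm[\partial v]\ \in\ \ZZ[\Pi].$$
By Lemma \ref{lem:moduli} it depends only on the degree $d$ of $\phi$, and we denote it by $U_d$. The next lemma is a version, with coefficients in $\ZZ[\Pi]$, of the multiplicativity of the relative Seidel morphism of \cite{HL}.

\begin{lemma}\label{lem:unit}
The element $U_1$ is a unit of $\ZZ[\Pi]$ and commutes with $\pi$.
\end{lemma}

\begin{proof}
The pairs $(x,\lambda)$ with $x\in L$ and $\lambda\in\pi_1(N,x)$ form a covering space of $L$. The map $v\mapsto(e(v),[\partial v])$ lifts $e$ to it, and the coefficient of $\lambda$ in $U_1$ is the local degree of this lift at $(x_0,\lambda)$. Local degrees are constant on each component of the covering space. These components are the $\pi$-conjugacy classes in $\Pi$, so $U_1$ commutes with $\pi$.

For constant $\phi$, take $K=0$ and a fixed almost complex structure. By weak exactness all solutions are constant, and they are regular. Hence $U_0=\pm1$.

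Now let $\phi_1,\phi_2$ be constant near $0$, and take $t_0\neq0$ in the arc around $0$ where $\phi_1$ is constant. Attach a second disc to the first by a boundary node at $t_0$. By the gluing theorem for a boundary node \cite{BC,FOOO}, the element $U(\phi_1\cdot\phi_2)$ counts the rigid pairs
$$(v_1,v_2)\in\MM_{\phi_1}\times\MM_{\phi_2},\qquad v_1(0)=x_0,\quad v_1(t_0)=v_2(0),$$
weighted by the class of the combined boundary loop. Gluing respects orientations up to a sign that depends only on the dimensions of the components containing $v_1$ and $v_2$. These two dimensions add up to $2n$.

For each pair of components, the count is an intersection number of closed manifolds. It does not change when $t_0$ moves to $0$, where the condition becomes $v_1(0)=v_2(0)=x_0$. As $x_0$ is a regular value, it is not attained on components of dimension less than $n$. So both dimensions equal $n$, and
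$$U(\phi_1\cdot\phi_2)=\pm\,U(\phi_1)\,U(\phi_2).$$
In particular $U_1U_{-1}=\pm1$ and $U_{-1}U_1=\pm1$.
\end{proof}

We shall use the following theorem of Jespers, Juriaans, de Miranda and Rog\'erio \cite{JJMR}: \emph{if $\pi$ is any group and $u$ is a unit of $\ZZ[\pi]$ with $u^{-1}\pi u=\pi$, then $u=wa$, where $a\in\pi$ and $w\in\ZZ[T]$ for a finite normal subgroup $T\subset\pi$.} It is not needed when $L$ is simply connected.

\begin{prop}\label{prop:cycle}
For each element of $\GG$ there is a diffeomorphism $F$, isotopic to a positive power of it, which has a degree one trivialisation $(\MM,e,h)$ with $\wp(h)=0$. If $\pi$ has no non-trivial finite normal subgroup, the fourth power suffices.
\end{prop}

\begin{proof}
Pass to the fourth power $f$, as in Lemma \ref{lem:spin}. Let $\theta\in\Pi$ lift the generator of $\pi_1(S^1)$. Then $U_1=u\theta$ with $u\in\ZZ[\pi]$. By Lemma \ref{lem:unit}, $u$ is a unit and $u^{-1}gu=\theta g\theta^{-1}$ for all $g\in\pi$. By the theorem just quoted, we may choose $\theta$ so that $U_1=w\theta$, where $w\in\ZZ[T]$ and $T$ is finite and normal. Changing $f$ by an isotopy, we may identify $N$ with $N_f$ in such a way that $f(x_0)=x_0$ and $\theta$ is the loop $x_0\times[0,1]$. Then $\theta g\theta^{-1}=f_*(g)$.

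Let $\MM'$ be the $n$-dimensional part of $\MM_{\id}$. The boundary values of its sections define a map $\MM'\times S^1\to N_f$, which is $\Psi_h$ for a homotopy $h$ from $e$ to $fe$. We have
$$w=\sum_{y\in e^{-1}(x_0)}\pm[h(y)].$$
The complexification of $\Psi_h^*TN_f$ is stably isomorphic to the pull-back of $TM$ by $(v,t)\mapsto v(t)$. This map extends over $\MM'\times D^2$. So $\Psi_h^*p(N_f)$ is pulled back from $\MM'$, and $\wp(h)=0$.

Since $w\theta$ commutes with $\pi$, the support of $w$ is invariant under $a\mapsto g\,a\,f_*(g)^{-1}$ for every $g\in\pi$. It is a non-empty subset of $T$. Hence $f_*(g)\in gT$ for all $g$. As $\pi$ is finitely generated, only finitely many automorphisms have this property. So $f_*$ has finite order $r$, and it preserves $T$.

Let $\MM$ be the union of the components of $\MM'$ that contain a point $y\in e^{-1}(x_0)$ with $[h(y)]\in T$. Two points of $e^{-1}(x_0)$ in the same component have tracks related by $a\mapsto g\,a\,f_*(g)^{-1}$. Thus all points of $e^{-1}(x_0)\cap\MM$ have their track in $T$. The degree of $e|_\MM$ is therefore the augmentation of the unit $w$, which is $\pm1$. We orient $\MM$ so that it is $1$.

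Put $j=r|T|$. If $[h(y)]=a\in T$, then
$$[h^{(j)}(y)]=\big(a\,f_*(a)\cdots f_*^{r-1}(a)\big)^{|T|}=1.$$
So $(\MM,e,h^{(j)})$ is a degree one trivialisation of $F=f^j$, and $\wp(h^{(j)})=0$ by \eqref{eq:wp}. When $T$ is trivial, $j=1$.
\end{proof}

\section{Proof of the theorem up to homotopy}\label{sec:homotopy}

A map $e:\MM\to Y$ of closed oriented $n$-manifolds has a transfer $e_!:H^k(\MM;e^*A)\to H^k(Y;A)$ for every local system $A$, defined by Poincar\'e duality. If $Y$ is connected, then $e_!e^*$ is multiplication by the degree. The following statement says that a fixed multiple of $e_!$ can be realised on loops of maps. Its proof is postponed to \S\ref{sec:transfer}.

\begin{prop}\label{prop:transfer}
For every $n$ there is an integer $c=c(n)\geq1$ with the following property. Let $e:\MM\to Y$ be a map of closed oriented $n$-manifolds, and let $\varphi:Y\to P$ be a map to a connected CW complex. Let $\gamma$ be a loop in $\Map(\MM,P)$ at $\varphi e$ with contractible tracks. Then there is a loop $\gamma'$ in $\Map(Y,P)$ at $\varphi$, with contractible tracks, such that
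$$\partial_\kappa\gamma'=c\cdot e_!\,\partial_\kappa\gamma$$
for every local system $A$ on $P$, every $k\geq2$ and every $\kappa\in H^{k+1}(P;A)$.
\end{prop}

\begin{theorem}\label{thm:cancel}
Let $Y$ be a closed connected oriented $n$-manifold, and let $F:Y\to Y$ have a degree one trivialisation. Then $F^m$, with $m=c(n)^{n-1}$, is homotopic to the identity by a homotopy whose track at $x_0$ is contractible.
\end{theorem}

\begin{proof}
Let $(\MM,e,h)$ be the trivialisation. For each component $\MM_i$, with its distinguished point as base point, $F_*$ fixes $e_*\pi_1(\MM_i)$ pointwise. If the degree $d_i$ of $e|_{\MM_i}$ is non-zero, then this subgroup has index dividing $d_i$. Since $\sum d_i=1$, we get $F_*=\id$ on $\pi_1(Y,x_0)$. Thus $F$ acts on $H^*(Y;A)$ for every $\pi_1(Y,x_0)$-module $A$. We have $e^*F^*=e^*$ and $e_!e^*=\id$, so
\begin{equation}\label{eq:cohom}
F^*=\id\quad\text{on }H^*(Y;A).
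\end{equation}

Let $q_k:Y\to P_k$ be the Postnikov tower. The fibration $P_k\to P_{k-1}$ has fibre $K(A,k)$, where $A=\pi_k(Y,x_0)$, and is classified by a twisted invariant $\kappa\in H^{k+1}(P_{k-1};A)$. We recall the obstruction theory for it \cite{Baues}. Let $a,a':B\to P_k$ be two maps and let $E$ be a homotopy between their projections to $P_{k-1}$. There is a difference class
$$\delta(a,a';E)\in H^k(B;A),$$
which vanishes if and only if $E$ lifts to a homotopy from $a$ to $a'$. It is natural in $B$ and additive under concatenation. With a suitable choice of sign, $\delta(a,a;\gamma)=\partial_\kappa\gamma$ for a loop $\gamma$ with contractible tracks. All the homotopies below have contractible tracks at the base points, so all coefficient systems are identified with $A$ through those points.

We prove by induction that $q_k$ is homotopic to $q_kF^{c^{k-1}}$, with contractible track at $x_0$. For $k=1$ this holds because $F_*=\id$. For the inductive step, rename $F^{c^{k-2}}$ as $F$ and $h^{(c^{k-2})}$ as $h$. We are given a homotopy $E$ from $q_{k-1}$ to $q_{k-1}F$. Put
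$$o=\delta(q_k,q_kF;E)\in H^k(Y;A),\qquad \gamma=(Ee)\cdot(q_{k-1}h)^{-1}.$$
Then $\gamma$ is a loop in $\Map(\MM,P_{k-1})$. Its track at the distinguished point of each component is contractible, so all its tracks are. The homotopy $q_{k-1}h$ lifts to $q_kh$, and hence has zero difference class. Therefore $e^*o=\partial_\kappa\gamma$. Proposition \ref{prop:transfer} gives a loop $\gamma'$ in $\Map(Y,P_{k-1})$, with contractible tracks, such that
$$\partial_\kappa\gamma'=c\cdot e_!e^*o=c\,o.$$
On the other hand, $E'=E\cdot(EF)\cdots(EF^{c-1})$ is a homotopy from $q_{k-1}$ to $q_{k-1}F^c$, and by \eqref{eq:cohom}
$$\delta(q_k,q_kF^c;E')=\sum_{i=0}^{c-1}(F^i)^*o=c\,o.$$
So $(\gamma')^{-1}\cdot E'$ has zero difference class and lifts to $P_k$. Its track at $x_0$ is contractible. This completes the induction.

Finally $q_n$ is $(n+1)$-connected and $Y$ has dimension $n$. So the homotopy from $q_n$ to $q_nF^m$ lifts to a homotopy from $\id$ to $F^m$.
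\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
Part (1) follows from Proposition \ref{prop:cycle} and Theorem \ref{thm:cancel}.

For part (2), represent a class by a smooth family of paths $g^s_t$, $s\in S^{k-1}$, from the identity to $\Ham_L(M)$, with $g^{s_0}$ constant. Put $f_s=(g^s_1|_L)^{-1}$. The Lagrangians $g^s_t(L)$ form a bundle over $S^{k-1}\wedge S^1=S^k$. Its vertical tangent bundle is orientable. The class $w_2+b$ of that bundle vanishes on the fibre, so it is pulled back from $H^2(S^k;\ZZ_2)$. After doubling the given class, we may therefore assume that the family is relatively spin.

Carry out \S\ref{ss:sections} with $\phi=\id$ and with $s$ as a parameter. Over $s_0$ use $K=0$ and a fixed almost complex structure. The proof of Lemma \ref{lem:moduli} shows that the parametrised moduli space is a closed oriented manifold. It maps to $Y=L\times S^{k-1}$ by $e(v,s)=(v(0),s)$. The boundary values give a homotopy $h$ from $e$ to $Fe$, where $F(x,s)=(f_s(x),s)$.

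Over $s_0$ the solutions are the constant ones, and they are regular. So $(x_0,s_0)$ is a regular value of $e$ with exactly one preimage, whose track is constant. The component through this preimage, suitably oriented, is a degree one trivialisation of $F$. By Theorem \ref{thm:cancel}, $F^m\simeq\id$ for some $m$ depending only on $n+k$. Projecting to $L$ shows that $s\mapsto f_s^m$ is null-homotopic in $\hAut(L)$. This map represents $m$ times the class of $s\mapsto f_s$.
\end{proof}

\section{A transfer for loops of maps}\label{sec:transfer}

\subsection{Linear combinations in nilpotent groups}
For a group $Q$, let $\ZZ[Q]$ be the free abelian group on its underlying set.

\begin{lemma}\label{lem:word}
For every $s\geq1$ there is an integer $c\geq1$ with the following property. For the nilpotent groups $Q$ of class at most $s$ there are maps of sets
$$\rho_Q:\ZZ[Q]\to Q,$$
natural with respect to homomorphisms, such that $\rho_Q(\sum n_q[q])=\prod q^{cn_q}$ whenever $Q$ is abelian.
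\end{lemma}

\begin{proof}
Let $\Phi$ be the free nilpotent group of class $s$ on symbols $x_q$, $q\in Q$. It is torsion-free, so it embeds in its Mal'cev completion $\exp\mathfrak f$, where $\mathfrak f$ is the free nilpotent rational Lie algebra on the elements $\log x_q$. We claim that, for a suitable $c$ depending only on $s$,
\begin{equation}\label{eq:word}
\exp\Big(c\sum n_q\log x_q\Big)\in\Phi
\end{equation}
for all integers $n_q$, almost all zero.

Choose a Hall basis of commutators. Every element of $\exp\mathfrak f$ is uniquely an ordered product of rational powers of basic commutators, and it lies in $\Phi$ exactly when all the exponents are integers \cite{Hall}. Setting a generator equal to $1$ kills the basic commutators that involve it and preserves the others. Hence the exponent of a given basic commutator in $\exp(\sum m_q\log x_q)$ can be computed in the free nilpotent group on the generators it involves. There are at most $s$ of these. So the exponent belongs to a finite list, depending only on $s$, of polynomials in the $m_q$ with rational coefficients and no constant term. A common denominator $c$ of their coefficients satisfies \eqref{eq:word}.

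Define $\rho_Q(\sum n_q[q])$ as the image of \eqref{eq:word} under the homomorphism $\Phi\to Q$, $x_q\mapsto q$. The element \eqref{eq:word} does not depend on the Hall basis, and it is compatible with any map of the sets of symbols. This gives naturality. Its image in the abelianisation of $\Phi$ is $\prod x_q^{cn_q}$, which gives the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}
We use standard facts about simplicial groups, for which we refer to \cite{Curtis71}. Replace $P$ by a reduced simplicial set, and let $\Gamma$ be its Kan loop group, so that $P\simeq\overline W\Gamma$. A simplicial set $S$ with an action of $\Gamma$ has an associated bundle over $P$. For a manifold $B$ mapping to $P$, let $[B;S]$ be the set of homotopy classes of sections of its pull-back to $B$. This is covariant in $S$. We take $B=Y$ or $B=\MM$, with the maps $\varphi$ and $\varphi e$.

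\medskip
\noindent{\it Loops as sections.}
The bundle associated with the conjugation action of $\Gamma$ on itself is the free loop fibration of $P$. The identity component $\Gamma^0$ gives the subbundle of contractible loops. Thus $[B;\Gamma^0]$ is the set of homotopy classes of loops in $\Map(B,P)$ with contractible tracks.

Let $\kappa\in H^{k+1}(P;A)$, and let $\mathcal K$ be the standard simplicial abelian group $K(A,k)$, with its action of $\pi_1P$. The class $\kappa$ is represented by a map $P\to\overline W(\mathcal K\rtimes\pi_1P)$. By adjunction this is a homomorphism $\Gamma\to\mathcal K\rtimes\pi_1P$ over $\pi_1P$. It restricts to a $\Gamma$-equivariant homomorphism
$$\bar\kappa:\Gamma^0\to\mathcal K.$$
The induced map $[B;\Gamma^0]\to[B;\mathcal K]=H^k(B;A)$ is $\partial_\kappa$, up to a universal sign that does not affect the statement.

\medskip
\noindent{\it A nilpotent quotient.}
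The simplicial group $\Gamma^0$ is free and connected; it is a loop group of the universal cover of $P$. Curtis's theorem \cite{Curtis65} says that the $r$-th term of the lower central series of such a group has vanishing homotopy groups in degrees less than $\log_2r$. Put $s=2^{n+1}$, and let $Q$ be the quotient of $\Gamma^0$ by the term of index $s+1$. Then $Q$ is nilpotent of class at most $s$ in each simplicial degree, and $\Gamma$ acts on it. The projection $\Gamma^0\to Q$ is an equivariant fibration with $n$-connected fibre. Hence
\begin{equation}\label{eq:onto}
[Y;\Gamma^0]\to[Y;Q]\quad\text{is onto.}
\end{equation}
Each $\bar\kappa$ factors through $Q$, because $\mathcal K$ is abelian.

Let $c=c(n)$ be the constant of Lemma \ref{lem:word} for this $s$, and apply that lemma in each simplicial degree. By naturality we obtain a simplicial and $\Gamma$-equivariant map $\rho:\ZZ[Q]\to Q$. Let $\iota:Q\to\ZZ[Q]$ be the inclusion of the basis, and let $\ell_\kappa:\ZZ[Q]\to\mathcal K$ be the linear extension of $\bar\kappa$. Naturality of $\rho$ for the homomorphism $\bar\kappa$ gives
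\begin{equation}\label{eq:linear}
\ell_\kappa\circ\iota=\bar\kappa,\qquad \bar\kappa\circ\rho=c\,\ell_\kappa.
\end{equation}

\medskip
\noindent{\it The transfer.}
Let $\AAA$ be a simplicial abelian group on which $\Gamma$ acts by automorphisms. Then $[B;\AAA]=H^0(B;\AAA)$ is cohomology with coefficients in a local system of chain complexes. The cap product with the fundamental class is a natural map
$$H^0(B;\AAA)\to H_n(B;\AAA),$$
and it is an isomorphism \cite{MS}. Indeed, when $\AAA$ has only one non-zero homotopy group, this is Poincar\'e duality with local coefficients. The general case follows by the five lemma, since only finitely many homotopy groups of $\AAA$ contribute. Conjugating $e_*$ by these isomorphisms gives a transfer
$$e_!:[\MM;\AAA]\to[Y;\AAA].$$
It commutes with equivariant homomorphisms of the coefficients, and for $\AAA=\mathcal K$ it is the usual one.

Now regard $\gamma$ as an element of $[\MM;\Gamma^0]$, and let $\bar\gamma$ be its image in $[\MM;Q]$. Consider
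$$\bar\gamma'=\rho_*\,e_!\,\iota_*\bar\gamma\ \in\ [Y;Q],$$
where the transfer has coefficients in $\ZZ[Q]$. By \eqref{eq:onto}, $\bar\gamma'$ lifts to some $\gamma'\in[Y;\Gamma^0]$. For every $\kappa$, \eqref{eq:linear} gives
$$\bar\kappa_*\bar\gamma'=c\,(\ell_\kappa)_*\,e_!\,\iota_*\bar\gamma=c\,e_!\,(\ell_\kappa)_*\iota_*\bar\gamma=c\,e_!\,\bar\kappa_*\bar\gamma.$$
That is, $\partial_\kappa\gamma'=c\,e_!\,\partial_\kappa\gamma$. \qed

\section{From homotopy to isotopy}

A homotopy $E$ from the identity of $L$ to a diffeomorphism $F$ defines a simple homotopy equivalence
$$\widehat E:L\times I\to L\times I,\qquad (x,t)\mapsto(E_t(x),t),$$
which is a diffeomorphism on the boundary. It thus defines an element of the smooth simple structure set $\mathcal S=\mathcal S_\partial(L\times I)$, which is a group under stacking. For $n\geq5$ there is an exact sequence of groups \cite[Chapter 10]{Wall}
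\begin{equation}\label{eq:surgery}
L^s_{n+2}(\ZZ[\pi])\to\mathcal S\xrightarrow{\ \nu\ }[\Sigma L_+,G/O].
\end{equation}
If $[\widehat E]$ is trivial, then $F$ is pseudo-isotopic to the identity.

The homotopy $E^{(m)}$ is homotopic, relative to its ends, to $E\cdot(EF)\cdots(EF^{m-1})$. This follows by repeated use of the square $(t,t')\mapsto E_t\circ E_{t'}$. Each piece $EF^i$ differs from $E$ by a diffeomorphism of the source. Therefore
\begin{equation}\label{eq:stack}
[\widehat{E^{(m)}}]=[\widehat E]^m\quad\text{in }\mathcal S.
\end{equation}

\begin{prop}\label{prop:normal}
Let $L$ be as in Theorem \ref{thm:homotopy}, with $n\geq5$. For every $f\in\GG$ there are an integer $j\geq1$ and a homotopy $E$ from the identity to $f^j$ with $\nu(\widehat E)=0$. If $L$ is simply connected, $j$ can be chosen to depend only on $n$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:cycle}, Theorem \ref{thm:cancel} and \eqref{eq:wp}, some power of $f$ is isotopic to a diffeomorphism $F$ with two properties:
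\begin{itemize}
\item it has a degree one trivialisation $(\MM,e,h)$ with $\wp(h)=0$;
\item there is a homotopy $E_0$ from $\id$ to $F$ with contractible track at $x_0$.
\end{itemize}
In the simply connected case this power is $4c^{n-1}$.

The loop $\gamma=(E_0e)\cdot h^{-1}$ in $\Map(\MM,L)$ has contractible tracks. By \eqref{eq:wp},
$$e^*\wp(E_0)=\wp(\gamma\cdot h)=\partial_{p(L)}\gamma.$$
Apply Proposition \ref{prop:transfer} with $P=Y=L$ and $\varphi=\id$, letting $\kappa$ run through the Pontryagin classes of $L$. We obtain a single loop $\gamma'$ in $\Map(L,L)$ with
$$\partial_{p(L)}\gamma'=c\,e_!e^*\wp(E_0)=c\,\wp(E_0).$$
By \eqref{eq:wp} again, the homotopy $E_1=(\gamma')^{-1}\cdot E_0^{(c)}$ from $\id$ to $F^c$ satisfies $\wp(E_1)=0$. This means that the homotopy equivalence $\Psi_{E_1}:L\times S^1\to N_{F^c}$ preserves the total Pontryagin class.

Let $\xi\in[\Sigma L_+,BO]$ be the image of $\nu(\widehat E_1)$. Its pull-back to $L\times S^1$ is, up to sign, the stable difference of $T(L\times S^1)$ and $\Psi_{E_1}^*TN_{F^c}$. The cohomology of $\Sigma L_+$ injects into that of $L\times S^1$ in positive degrees. The product formula for Pontryagin classes, which holds modulo elements of order two, gives $2p_i(\xi)=0$ for all $i>0$. Thus $2\nu(\widehat E_1)$ lies in the kernel of the homomorphism induced by
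$$(p_1,p_2,\dots):G/O\to\prod_{i\geq 1}K(\ZZ,4i).$$
This map is a rational equivalence of spaces of finite type, so its homotopy fibre $R$ has finite homotopy groups. The kernel is the image of $[\Sigma L_+,R]$. It is therefore annihilated by $a(n)=\prod_{1\leq i\leq n+1}|\pi_iR|$. By \eqref{eq:stack}, the homotopy $E_1^{(2a(n))}$ has trivial normal invariant. Following it by an isotopy to the corresponding power of $f$ does not change this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $L$ is simply connected, the Wall group in \eqref{eq:surgery} acts by connected sum with homotopy spheres that bound parallelisable manifolds. So $\ker\nu$ is a quotient of the finite group $bP_{n+2}$ \cite{KM}. Let $j$ and $E$ be as in Proposition \ref{prop:normal}, and put $C(n)=j\,|bP_{n+2}|$. By \eqref{eq:stack}, $f^{C(n)}$ is pseudo-isotopic to the identity. Cerf's theorem \cite{Cerf} says that pseudo-isotopy implies isotopy for closed simply connected manifolds of dimension at least five. Hence $f^{C(n)}\in\Diff_0(L)$.

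It remains to see that the torsion group $\GG/\Diff_0(L)$ is finite. By a theorem of Sullivan and Wilkerson \cite{Sullivan,Wilkerson}, $\pi_0\hAut(L)$ maps with finite kernel to an arithmetic group, and so to some $GL_r(\ZZ)$. Torsion subgroups of $GL_r(\ZZ)$ are finite. So $\GG/\Diff_0(L)$ has finite image in $\pi_0\hAut(L)$.

By the $h$-cobordism theorem and Cerf's theorem, the kernel of $\pi_0\Diff(L)\to\pi_0\hAut(L)$ is a quotient of $\mathcal S$. By \eqref{eq:surgery}, $\mathcal S$ is an extension of a finitely generated abelian group by a finite cyclic group. This kernel is therefore polycyclic, and its torsion subgroups are finite. It follows that $\GG/\Diff_0(L)$ is finite.
\end{proof}

\begin{remark}\label{rmk:finitepi}
{\rm Proposition \ref{prop:normal} holds for every fundamental group. If $\pi$ is finite and $n\geq5$ is odd, then $L^s_{n+2}(\ZZ[\pi])$ is finite \cite{Wall}, and it follows that every element of $\GG$ has finite order up to pseudo-isotopy. In general, the obstructions that our argument leaves open lie in the image of the Wall group in $\mathcal S$ and in the pseudo-isotopy group of $L$.}
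\end{remark}

\end{document}
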